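\documentclass{article}
\usepackage{amsmath,amssymb}
\newcommand{\Om}{\Omega}
\newcommand{\bR}{\mathbb R}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\bH}{\mathbb H}
\newcommand{\bP}{\mathbb P}
\newcommand{\RP}{\mathbb{RP}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\HP}{\mathbb{HP}}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cV}{\mathcal V}
\newcommand{\cW}{\mathcal W}
\newcommand{\Bo}{\mathsf B}
\newcommand{\eps}{\varepsilon}
\newcommand{\co}{\colon\,}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defin}[thm]{Definition}
\newtheorem{prob}[thm]{Problem}
\newenvironment{demo}{\par\noindent{\em Proof}. }{$\square$\par\medskip}
\newenvironment{labeleddemo}[1]{\par\noindent{\em #1}. }{$\square$\par\medskip}
\newenvironment{defn}{\begin{defin}\em}{\end{defin}}
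\numberwithin{equation}{section}

\begin{document}
\title{The size of the Yamabe invariant\\ in high dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The Yamabe invariant of a closed $n$-manifold is at most that of the
sphere, which is about $2\pi e\,n$. We show that for every simply connected
manifold of dimension $n\ge5$ it is either zero or at least
$10^{-2/n}Y(S^n)$. A nonzero invariant therefore lies within $79$ of the
upper bound, whatever the dimension. We prove the same estimate, with a
constant depending only on the fundamental group, for spin manifolds of
positive scalar curvature whose fundamental group is any finite $2$-group,
or has a finite classifying space, or belongs to certain wider classes.
There are two new geometric ingredients. One is a surgery theorem, valid in
codimension three, with a constant independent of the dimension. The other
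is a family of singular $\RP^3$-fibrations, which lets us represent bordism
classes by manifolds of bounded local complexity.
\end{abstract}

\section{Introduction}\label{sec:intro}

Let $M$ be a closed manifold of dimension $n\ge3$. By the solution of the
Yamabe problem \cite{Sc}, each conformal class $[g]$ contains a metric of
volume one that minimizes the total scalar curvature among such metrics.
The minimum is the Yamabe constant $Y(M,g)$, and the Yamabe invariant
\cite{Kob} is
\[
Y(M)=\sup_g Y(M,g).
\]
Aubin's inequality \cite{Aub} gives $Y(M)\le Y(S^n)$, and Stirling's
formula gives
\begin{equation}\label{eq:sphere}
2\pi e\,(n-1)<Y(S^n)<2\pi e\,n .
\end{equation}

A good deal is known about the \emph{sign} of $Y(M)$. It is positive
exactly when $M$ has a metric of positive scalar curvature. For simply
connected $M$ with $n\ge5$, this happens unless $M$ is spin with
$\alpha(M)\ne0$ \cite{GL,S1}, and in that case $Y(M)=0$ \cite{P}.
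Botvinnik and Rosenberg \cite{BR} proved nonnegativity for many manifolds
with finite fundamental group. In the other direction, a recent preprint
\cite{OAI} shows that $Y(M)<0$ when the simplicial volume is nonzero.

This paper is about the \emph{size} of $Y(M)$ when it is positive. We
measure it by
\[
\Theta(M)=\bigl(Y(M)/Y(S^n)\bigr)^{n/2}\in(0,1].
\]
By \eqref{eq:sphere},
\begin{equation}\label{eq:additive}
\Theta(M)\ge\theta\quad\text{implies}\quad
Y(M)\ge Y(S^n)-4\pi e\log(1/\theta).
\end{equation}
So a bound on $\Theta$ that is independent of $n$ determines $Y(M)$ up to a
bounded error. Our first result gives such a bound for all simply connected
manifolds.

\begin{thm}\label{thm:A}
Let $M$ be a closed simply connected manifold of dimension $n\ge5$. Unless
$M$ is spin with $\alpha(M)\ne0$,
\[
10^{-2/n}\,Y(S^n)\le Y(M)\le Y(S^n).
\]
In particular, either $Y(M)=0$ or $Y(M)>Y(S^n)-79$.
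\end{thm}

The second result concerns manifolds that are not simply connected.

\begin{thm}\label{thm:B}
Let $\pi$ be a group of one of the following two kinds.
\begin{enumerate}
\item A finite group whose Sylow subgroups at odd primes are cyclic or
elementary abelian. There is no condition on the Sylow $2$-subgroup.
\item A virtually torsion-free group whose finite subgroups are $2$-groups,
and which acts on a contractible CW complex with finite stabilizers and
finitely many orbits of cells.
\end{enumerate}
Then there is $\theta(\pi)>0$ such that every closed connected spin
manifold $M$ of dimension $n\ge5$, with fundamental group $\pi$ and
$Y(M)>0$, satisfies $\Theta(M)\ge\theta(\pi)$. Hence
\[
Y(S^n)-C(\pi)\le Y(M)\le Y(S^n)
\]
with $C(\pi)$ independent of $n$ and $M$.
\end{thm}

For finite groups the method also identifies the sign in large dimensions,
in terms of the Rosenberg index $\alpha(M)\in KO_n(\bR\pi)$.

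\begin{cor}\label{cor:C}
Let $\pi$ be as in Theorem \ref{thm:B}(1). For all sufficiently large $n$,
a closed connected spin $n$-manifold with fundamental group $\pi$ has
$Y(M)=0$ if $\alpha(M)\ne0$, and $Y(M)\ge Y(S^n)-C(\pi)$ if $\alpha(M)=0$.
\end{cor}

The proofs go through bordism, so we need a surgery theorem that loses only
a fixed amount of $\Theta$. For a disconnected manifold, $\Theta$ means the
minimum over the components.

\begin{thm}\label{thm:surgery}
Let $M$ be a closed manifold of dimension $n\ge5$ whose components have
positive Yamabe invariant. If $M'$ is obtained from $M$ by surgeries of
codimension at least $3$, then
$\Theta(M')\ge\min\{\Theta(M),\tfrac1{10}\}$.
\end{thm}

We also need bordism generators with $\Theta$ bounded below. Bundles with a
\emph{fixed} fiber, such as $\HP^2$, have this property. For finite groups,
bundles do not suffice, and one has to glue bundles with different fibers
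along faces, as in the Toda bracket construction of \cite{BR}. We show that
for a given $2$-group, boundedly many faces and a fixed list of fibers are
enough, up to finitely many classes and their Bott multiples. The key is to
allow one type of singular fiber: an $\RP^3$ that jumps to an $\RP^4$.

The closest earlier work is that of Ammann, Dahl and Humbert. They proved
$Y(M')\ge\min\{Y(M),\Lambda_{n,k}\}$ for $k$-dimensional surgeries with
$k\le n-3$, where $\Lambda_{n,k}>0$ \cite{ADH1}. This gives a gap above
zero for simply connected manifolds in each fixed dimension. In
\cite{ADH2,ADH3,ADH4} they obtained explicit bounds for $2$-connected
manifolds, and for simply connected ones in dimensions $5$ and $6$, where
their bounds are better than ours. Their formulas for $2\le k\le n-4$ are
already uniform in $n$ in our sense. Surgery of codimension three is needed
as soon as $M$ is not $2$-connected, and to our knowledge no explicit
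constant was known for it when $n\ge7$. We use their neck metrics and adapt
their product inequality, but replace their analysis of solutions of the
Yamabe equation by a localization argument. The qualitative content of
Corollary \ref{cor:C} includes the Gromov-Lawson-Rosenberg conjecture for
these groups in large dimensions. For results on that conjecture in all
dimensions $n\ge5$, see \cite{BGS,Mal,BGR,H1,H2}.

Theorem \ref{thm:B} leaves out general Sylow subgroups at odd primes, and
our proof does not give a value for $\theta(\pi)$.

Section \ref{sec:red} states the topological results that we quote. Section
\ref{sec:analytic} proves Theorem \ref{thm:surgery} and an estimate for
collapsing metrics, and Section \ref{sec:sc} deduces Theorem \ref{thm:A}.
Section \ref{sec:faces} constructs the singular fibrations. Section
\ref{sec:nsc} proves Theorem \ref{thm:B} and Corollary \ref{cor:C}.

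\section{Topological Reduction Tools}\label{sec:red}

We write $\Om_*$ for spin bordism and $\Om_*^+(X)\subseteq\Om_*(X)$ for the
classes represented by manifolds of positive scalar curvature. Fix a Bott
manifold $\Bo$, that is, a simply connected spin $8$-manifold with
$\widehat A(\Bo)=1$. The $ko$-homology of a finite spectrum is a finitely
generated module over the Noetherian ring $\bZ[\Bo]$. We write $X_{hG}$ for
the Borel construction and $X^\tau$ for the Thom space of a bundle $\tau$.

\begin{thm}[\cite{GL,RS2}]\label{thm:bordism}
Let $M$ be closed and connected, of dimension $n\ge5$. Suppose that $M$ is
spin with fundamental group $\pi$ and is spin bordant to $M'$ over $B\pi$,
or that $M$ is simply connected, not spin, and oriented bordant to $M'$.
Then $M$ is obtained from $M'$ by surgeries of codimension at least $3$.
\end{thm}

An $\HP^2$-bundle always has structure group $PSp(3)$, and a $\CP^2$-bundle
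has the isometry group of $\CP^2$ as structure group.

\begin{thm}\label{thm:generators}
\begin{enumerate}
\item \textup{(Stolz, Kreck-Stolz \cite{S1,KS})} The kernel of
$\alpha\co\Om_n\to ko_n$ is generated by $\HP^2$-bundles.
\item \textup{(Stolz \cite{S2})} After localizing at $2$, the sequence
\[
M\mathrm{Spin}_{n-8}(C\wedge BPSp(3)_+)\to M\mathrm{Spin}_n(C)\to
ko_n(C)\to0
\]
is exact for every spectrum $C$. The first map takes an $\HP^2$-bundle to
its total space.
\item \textup{(F\"uhring \cite{F1})} For $n\ge1$, the oriented bordism
group in dimension $n$ is generated by $\CP^2$-bundles.
\end{enumerate}
\end{thm}

Part (2) is usually stated for spaces. It passes to spectra by suspension
and colimits.

\begin{thm}[Rosenberg, Stolz \cite{RS1}]\label{thm:stable}
If $M$ is spin with finite fundamental group, then $\alpha(M)=0$ if and
only if $M\times\Bo^k$ has positive scalar curvature for some $k$.
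\end{thm}

\begin{prop}[Mathew, Naumann, Noel \cite{MNN}]\label{prop:MNN}
Let $G$ be a finite $2$-group and let $h$ be $ko$ or $ko/2^b$. There is a
finite $G$-complex $F$ such that
\[
h_*\bigl((Z\times F)_{hG}^\tau\bigr)\to h_*(Z_{hG}^\tau)
\]
is onto for every $G$-complex $Z$ and $G$-vector bundle $\tau$ over $Z$.
For $h=ko$ the isotropy groups of $F$ are cyclic or elementary abelian. For
$h=ko/2^b$ they are elementary abelian.
\end{prop}

\begin{demo}
Suppose that the Borel $G$-spectrum of $h$ is nilpotent for a family of
subgroups, in the sense of \cite{MNN}. Then $h\wedge F_+\to h$ has a
Borel-equivariant section for some finite complex $F$ with isotropy in the
family. It is shown there that $ko$ is nilpotent for the cyclic and
elementary abelian subgroups.

For $ko/2^b$, by \cite[Theorem A]{MNN}, it remains to see that the Euler
class of the reduced regular representation of a cyclic group of order
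$2m\ge4$ acts nilpotently. Since $\eta$ is nilpotent and
$ko\wedge C\eta\simeq ku$, it is enough to treat $ku/2$. Let $x$ and $y$ be
the Euler classes of a faithful character $\chi$ and of $\chi^m$, and let
$v$ be the Bott class. Modulo $2$ we have $y\equiv v^{m-1}x^m$ and
$vy^2\equiv0$, so $y^3\equiv0$. The representation $\chi^m$ is contained in
twice the reduced regular representation, and the claim follows.
\end{demo}

\section{Analytic Tools}\label{sec:analytic}

Let $(X,g)$ be a Riemannian $n$-manifold, not necessarily compact, with
scalar curvature $s_g$. Put $a_n=\frac{4(n-1)}{n-2}$, $p=\frac{2n}{n-2}$,
and
\[
\cE(u)=\int_X a_n|\nabla u|^2+s_gu^2,\qquad
Y(X,g)=\inf_u\frac{\cE(u)}{\|u\|_p^2},
\]
where $u$ is Lipschitz with compact support. This is a conformal invariant.
When it is nonnegative, set $\Theta(X,g)=(Y(X,g)/Y(S^n))^{n/2}$. We also
set $\Theta(\bR^m)=1$ for every $m$.

For $A>0$ write $[A]_k=(2A/\pi ek)^{k/2}$. The Euclidean Sobolev constant
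in dimension $k\ge3$ is
\[
S_k=Y(S^k)/a_k=\pi k(k-2)\bigl(\Gamma(k/2)/\Gamma(k)\bigr)^{2/k}.
\]
By Stirling's formula,
$\sigma_k:=[S_k]_k=\sqrt2\,(1-2/k)^{k/2}e^{\delta_k}$ with
$0<\delta_k<1/(6k)$. This gives \eqref{eq:sphere}, and also
\begin{equation}\label{eq:sigma}
0.272<\sigma_k<0.521\qquad(k\ge3).
\end{equation}

We start with a version of the product inequality of \cite{ADH2} that
allows potentials and factors of low dimension.

\begin{lemma}\label{lem:product}
Let $V$ and $W$ have dimensions $v\ge3$ and $w\ge1$, and let $n=v+w$.
Suppose that functions $P_V,P_W$ and constants $A_V,A_W>0$ satisfy
\begin{align}
A_V\|u\|^2_{2v/(v-2)}&\le\int_V|\nabla u|^2+P_Vu^2,\label{eq:V}\\
A_W\int_W|u|^{2+4/w}&\le\Bigl(\int_W|\nabla u|^2+P_Wu^2\Bigr)
\Bigl(\int_Wu^2\Bigr)^{2/w}\label{eq:W}
\end{align}
for all test functions, and that $s_{V\times W}/a_n\ge P_V+P_W$. Then
\[
\Theta(V\times W)\ge[A_V]_v\,[A_W]_w/\sigma_n .
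\]
\end{lemma}

\begin{demo}
Given $u$ on $V\times W$, define functions on $V$ by $U^2=\int_Wu^2$ and
$D=\int_W|\nabla_Wu|^2+P_Wu^2$. Put $I_W=\int_VD$ and
$I_V=\int_{V\times W}|\nabla_Vu|^2+P_Vu^2$. Since
$|\nabla U|^2\le\int_W|\nabla_Vu|^2$, inequality \eqref{eq:V} gives
$A_V\|U\|^2_{2v/(v-2)}\le I_V$. H\"older's inequality and \eqref{eq:W} give
\[
\int_W|u|^p\le(D/A_W)^{w/(n-2)}\,U^{2v/(n-2)} .
\]
Integrate over $V$, using H\"older's inequality with exponents
$\frac{n-2}w$ and $\frac{n-2}{v-2}$. The result is
$\|u\|_p^2\le(I_W/A_W)^{w/n}(I_V/A_V)^{v/n}$. Finally,
\[
\cE(u)/a_n\ge I_V+I_W\ge n\,(I_V/v)^{v/n}(I_W/w)^{w/n}
\]
by the inequality of arithmetic and geometric means.
\end{demo}

We need \eqref{eq:W} in four cases.
\begin{itemize}
\item For $w\ge3$ it follows by H\"older's inequality from the analogue of
\eqref{eq:V}, with the same constant and potential.
\item On $\bR$ it holds with $A_W=1$ and $P_W=0$, because
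$\|u\|_\infty^2\le\|u\|_2\|u'\|_2$. Here $[1]_1>0.48$.
\item On the Euclidean or a hyperbolic plane, apply
$2\sqrt\pi\|f\|_2\le\|\nabla f\|_1$ to $f=u^2$. This gives $A_W=\pi$ and
$P_W=0$, with $[\pi]_2=1/e$.
\item On the unit sphere $S^2$, the isoperimetric inequality
$L^2\ge4\pi A-A^2$ gives $2\sqrt{\pi A}\le L+A$, and so
$2\sqrt\pi\|f\|_2\le\|\nabla f\|_1+\|f\|_1$. Taking $f=u^2$ gives
$A_W=4\pi/(4+1/P_W)$ for any constant $P_W>0$.
\end{itemize}

\begin{cor}\label{cor:product}
Suppose that $V$ and $W$ have nonnegative scalar curvature, that
$\dim V\ge3$, and that $W$ is Euclidean or has dimension at least $3$. Then
\[
\Theta(V\times W)\ge0.14\,\Theta(V)\,\Theta(W).
\]
\end{cor}

\begin{demo}
Take $P_V=s_V/a_v$, and similarly for $W$, or $P_W=0$ if $W$ is Euclidean.
The numbers $a_k$ decrease with $k$, so Lemma \ref{lem:product} applies.
Now use \eqref{eq:sigma}.
\end{demo}

Let $H^v_c$ be the simply connected $v$-manifold of constant curvature
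$-c^2$.

\begin{lemma}\label{lem:model}
Let $n=v+w\ge5$ with $v\ge1$ and $w\ge2$, and let $0\le c\le1$. On
$X=H_c^v\times S^w$ we have $\cE(u)\ge\|u\|_2^2$, and $\Theta(X)\ge1/10$.
\end{lemma}

\begin{demo}
The spectrum of $H^v_c$ starts at $c^2(v-1)^2/4$. Hence
\[
\cE(u)\ge\Bigl(w(w-1)-c^2\,\frac{(v-1)(w-1)}{n-2}\Bigr)\|u\|_2^2
\ge\|u\|_2^2 .
\]
If $v=1$, then $X$ is conformal to an open subset of $S^n$, so $\Theta=1$.
In the other cases we use the identity
\[
\frac{s_X}{a_n}=-c^2\,\frac{v(v-2)}4+\frac{w(w-2)}4
+\frac{(1-c^2)\,vw}{4(n-1)} .
\]
In dimensions at least $3$, the first two terms are the conformal
potentials of $H_c^v$ and $S^w$, for which \eqref{eq:V} holds with the
Euclidean constant. The third term is nonnegative. So Lemma
\ref{lem:product} gives $\Theta\ge0.14$ when $v,w\ge3$. It gives
$\Theta\ge\sigma_w/(e\sigma_n)>0.14$ when $v=2$, with the sphere as the
factor $V$.

Now let $w=2$. If $c^2\le1/8$, the third term is at least $21/64$, and we
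use this as the potential on $S^2$. Then $[A_W]_2=21/(37e)>0.208$, so
$\Theta>0.108$. If $c^2\ge1/8$, rescale $X$ to the product of $H_1^v$ with
a sphere of radius $c$, and compare with $H_1^v\times S^2$, which is
conformal to an open subset of $S^n$. The volume form is multiplied by
$c^2$, and the integrand of $\cE$ does not decrease. Hence
$\Theta\ge c^2\ge1/8$. (This comparison is taken from \cite{ADH4}.)
\end{demo}

The next lemma passes from local to global estimates. It is the IMS
localization formula for Schr\"odinger operators, combined with the triangle
inequality.

\begin{lemma}\label{lem:IMS}
Let $(X,g)$ be closed, and let $\chi_i$ be finitely many Lipschitz
functions with $\sum\chi_i^2=1$ and
$a_n\sum|\nabla\chi_i|^2\le\delta\kappa$, where $\kappa>0$ and
$0<\delta<1$. Suppose that
\begin{equation}\label{eq:local}
\cE(u)\ge\mu\|u\|_p^2\quad\text{and}\quad\cE(u)\ge\kappa\|u\|_2^2
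\end{equation}
whenever $u$ is supported in the support of some $\chi_i$, with $\mu>0$.
Then $Y(X,g)\ge(1-\delta)\mu$.
\end{lemma}

\begin{demo}
We have
\[
\sum\cE(\chi_iu)=\cE(u)+a_n\int u^2\sum|\nabla\chi_i|^2
\le\cE(u)+\delta\sum\cE(\chi_iu).
\]
Also $\|u\|_p^2=\|\sum\chi_i^2u^2\|_{p/2}\le\sum\|\chi_iu\|_p^2
\le\mu^{-1}\sum\cE(\chi_iu)$.
\end{demo}

When the scalar curvature is bounded below, the second inequality in
\eqref{eq:local} shows that $\cE$ dominates the $H^1$-norm. So both
inequalities survive, with almost the same constants, a change of metric
that is almost an isometry and changes the scalar curvature uniformly
little.

\medskip
\begin{labeleddemo}{Proof of Theorem \ref{thm:surgery}}
It suffices to treat one surgery, on a sphere $S^k$ with $w=n-k-1\ge2$. Let
$g_1$ be a metric on $M_1=M$ with positive Yamabe constant, and let $g_2$
be the round metric on $M_2=S^n$. Then $M'$ is the union of
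$M_1\setminus S^k$ and $M_2\setminus S^k$ along a neck. We use the neck
metrics of \cite{ADH1}.

Let $r$ be the distance to $S^k$ in $M_i$. Choose a conformal metric
$\hat g_i$ on $M_i\setminus S^k$ that equals $r^{-2}g_i$ for small $r$. In
Fermi coordinates, with $\tau_i=-\log r$,
\[
\hat g_i=d\tau_i^2+e^{2\tau_i}h_i+g_{S^w}+E_i,\qquad h_i=g_i|_{S^k}.
\]
The error $E_i$ and its derivatives are $O(e^{-\tau_i})$ with respect to
the sum of the other terms. Since $Y(M_i,g_i)>0$, the energy of $g_i$
dominates the $H^1$-norm. By Hardy's inequality in codimension at least
$3$, it also dominates $\int r^{-2}u^2$. By conformal invariance,
\eqref{eq:local} therefore holds on $(M_i\setminus S^k,\hat g_i)$ with
$\mu=Y(M_i,g_i)$ and some $\kappa\in(0,1]$.

Fix a smooth concave function $F$ with $F(x)=3-|x|$ for $|x|\ge1$. Fix a
smooth path of metrics $h(x)$ on $S^k$, equal to $h_1$ for $x\le-1$ and to
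$h_2$ for $x\ge1$. For large $L$, glue by $\tau_1=3L+t$ and $\tau_2=3L-t$.
Define $g_L$ to be $\hat g_1$ or $\hat g_2$ outside the region $|t|\le2L$,
and on that region put
\[
g_L=dt^2+e^{2f(t)}h(t/L)+g_{S^w}+\psi(t/L)E_i,\qquad f(t)=LF(t/L).
\]
Here $\psi$ vanishes on $[-1,1]$ and equals $1$ where $|x|\ge3/2$.

Fix a large $T$. Choose functions $\chi_j(t)$ with $\sum\chi_j^2=1$ and
$\sum(\chi_j')^2\le C/T^2$, as follows. Two of them extend by $1$ over the
bulk of $M_1$ and of $M_2$, and are supported where $|t|\ge2L$. The others
are supported in intervals of length $T$ inside $|t|\le2L+T$. Multiply each
of these others by a quadratic partition of unity on $S^k$ subordinate to
balls of radius $1/L$. On this part of the neck $f\ge L-T$, so this adds
only $O(L^2e^{-2(L-T)})$ to the sum of the squared gradients.

Consider one of the resulting patches, centered at $t_0$, and put
$c=|f'(t_0)|\le1$. As $L\to\infty$, the patch is $(1+o(1))$-bi-Lipschitz to
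an open subset of $H_c^{k+1}\times S^w$, in horospherical coordinates. Its
scalar curvature is $w(w-1)-k(k+1)c^2+o(1)$, which is that of the model up
to $o(1)$. These estimates are uniform over the patches. Lemmas
\ref{lem:model} and \ref{lem:IMS} now give
\[
\liminf_{L\to\infty}Y(M',g_L)\ge\Bigl(1-\frac{C'}{\kappa T^2}\Bigr)
\min\bigl\{Y(M,g_1),\,10^{-2/n}Y(S^n)\bigr\}.
\]
Let $T\to\infty$ and take the supremum over $g_1$.
\end{labeleddemo}

We turn to fibered manifolds. For products, the limit of the Yamabe
constant under shrinking of a factor was found in \cite{AFP}. The use of
variable exponents below goes back to Cheeger and Gromov \cite{CG}.

\begin{defn}\label{def:collapse}
A \emph{chart} consists of the following data:
\begin{itemize}
\item an open set $O\subseteq\bR^m$ with a Riemannian metric;
\item closed connected manifolds $F_1,\dots,F_k$ of dimension at least $3$,
with metrics of positive scalar curvature;
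\item a connection on each trivial bundle $O\times F_i$ whose parallel
transport is isometric;
\item smooth \emph{weights} $\phi_i\co O\to[0,1]$ with
$\max_i\phi_i\equiv1$.
\end{itemize}
For $0<\eps<1$ it carries the connection metric $g_\eps$ on
$O\times\prod F_i$ in which lengths along $F_i$ are multiplied by
$\eps^{\phi_i}$. We allow two variants.

In a \emph{hypersurface chart}, $F_1=\RP^4$ with curvature $1$, and we are
given $A\co O\to\bR^5$ whose derivative at each zero is a Riemannian
submersion. We restrict $g_\eps$ to the hypersurface
$\langle A(x),y_1\rangle=0$, where $y_1\in F_1$.

In a \emph{quotient chart}, $k=1$, and we divide by a finite group $H$ of
bundle automorphisms that acts freely and preserves all the metrics.

A \emph{collapsing family} on a compact manifold is a family of metrics
$g_\eps$ that has this form on each set of a finite open cover. If there is
a boundary, we require the family to be a product near it.
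\end{defn}

\begin{prop}\label{prop:collapse}
If a closed manifold $X$ has a collapsing family, then $Y(X)>0$ and
\[
\Theta(X)\ge\min_{\mathrm{charts}}\ \frac1{|H|}\prod_{i=1}^k
\bigl(0.14\,\Theta(F_i)\bigr).
\]
Here $\Theta(F_i)$ refers to the given metric, and $|H|=1$ except in
quotient charts. In a hypersurface chart, $\Theta(F_1)$ is replaced by an
absolute constant $\theta_0>0$.
\end{prop}

\begin{demo}
\emph{Step 1: a singular model.} Let
$\cV_0=\{(a,y)\in\bR^5\times\RP^4:a\perp y\}$ with the induced metric, and
put $\varrho=|a|$. The function $\langle a,y\rangle$ has gradient $(y,a)$,
and along $\cV_0$ its Hessian is $2\langle\dot a,\dot y\rangle$. So the
second fundamental form is trace-free, with squared norm
$6/(1+\varrho^2)+2/(1+\varrho^2)^2$. The ambient Ricci curvature in the
normal direction is $3\varrho^2/(1+\varrho^2)$. The Gauss equation gives
\[
s_{\cV_0}=6-\frac2{(1+\varrho^2)^2}\ge4 .
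\]
At infinity $\cV_0$ converges to $\bR^5\times\RP^3$. It therefore has
bounded geometry and is quasi-isometric to $\bR^5$. The Sobolev inequality
for bounded geometry \cite{Aub} gives $\Theta(\cV_0)>0$. Let $\theta_0$ be
the smaller of $\Theta(\cV_0)$ and $\Theta(\RP^3)$.

\emph{Step 2: pointed limits.} Take a sequence $\eps\to0$ and base points
in $X$. After passing to a subsequence, they lie in one chart, over points
$x_\eps$ converging in $O$. We may also assume that each
$\lambda_i=\eps^{\phi_i(x_\eps)-1}$ converges in $[1,\infty]$, and that one
of them equals $1$. Write $x=x_\eps+\eps\xi$. When $\lambda_i\to\infty$,
use normal coordinates on $F_i$, rescaled by $\lambda_i$.

Since $\eps\log\eps\to0$, the functions $\eps^{\phi_i(x)-\phi_i(x_\eps)}$
tend smoothly to $1$ on bounded sets of $\xi$. The connection terms in
$\eps^{-2}g_\eps$ have size $\lambda_i\eps\le1$. They tend to zero if
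$\lambda_i$ is bounded, and otherwise to constants along a subsequence. So
$\eps^{-2}g_\eps$ converges smoothly to the product of a Euclidean space
with those $F_i$ for which $\lambda_i$ is bounded, scaled by
$\lim\lambda_i$. In a quotient chart, the limit is divided by a subgroup of
$H$.

In a hypersurface chart, put $b=|A(x_\eps)|$. There are three cases.
\begin{itemize}
\item If $\lambda_1$ and $b/\eps$ are bounded, then $A/\eps$ converges to
an affine Riemannian submersion. The factor $\RP^4$ and five flat
directions are replaced by a rescaled copy of $\cV_0$.
\item If $\lambda_1$ is bounded and $b/\eps\to\infty$, then $A/b$ converges
to a constant, and $\RP^4$ is replaced by $\RP^3$.
\item If $\lambda_1\to\infty$, the defining function has gradient at least
$c(\eps+b/\lambda_1)$ at the base point. This comes from the derivative in
$\xi$ when $b$ is small, and from the derivative along $F_1$ otherwise,
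since $\lambda_1\le1/\eps$. On bounded sets its higher derivatives are
$O(\eps^2+\eps/\lambda_1+b/\lambda_1^2)$, which is of smaller order. So the
limit is a hyperplane in the flat factor.
\end{itemize}

In all cases the limit has scalar curvature at least a fixed $\kappa>0$. By
Corollary \ref{cor:product} and scale invariance, its $\Theta$ is at least
the number in the statement. For quotients we use that dividing by a free
action of $H$ divides $\Theta$ by at most $|H|$, as one sees by lifting
test functions.

\emph{Step 3: localization.} Euclidean spaces, closed manifolds and $\cV_0$
are doubling metric spaces. This property passes with controlled constants
to rescalings, products and finite quotients. So there is $D$ such that, in
each limit and for every $R$, an $R$-separated subset of a $5R$-ball has at
most $D$ points.

Fix $R$, and choose a maximal $R$-separated set $\{z\}$ for
$\eps^{-2}g_\eps$. Put $\psi_z=\max\{0,\,2-d(\cdot,z)/R\}$ and
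$\chi_z=\psi_z/(\sum\psi_{z'}^2)^{1/2}$. For small $\eps$, Step 2 shows
that $\sum|\nabla\chi_z|^2\le D/R^2$. It also shows that \eqref{eq:local}
holds on each $2R$-ball with almost the constants of the limits. Apply
Lemma \ref{lem:IMS}, let $\eps\to0$, and then let $R\to\infty$.
\end{demo}

\section{Applications to Simply Connected Manifolds}\label{sec:sc}

A bundle with fiber $F$ and isometric structure group has a collapsing
family with one fiber, of weight $1$. This includes products. So when $F$
has positive scalar curvature and dimension at least $3$, the total space
$X$ satisfies
\begin{equation}\label{eq:bundle}
\Theta(X)\ge0.14\,\Theta(F),
\end{equation}
whatever the base.

\medskip
\begin{labeleddemo}{Proof of Theorem \ref{thm:A}}
The standard metrics on $\CP^2$ and $\HP^2$ are Einstein, so they realize
their Yamabe constants by Obata's theorem. Their $\Theta$ is thus the ratio
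of their volume to that of the round sphere with the same scalar curvature.
These ratios are $3/4$ and $256/343$. By \eqref{eq:bundle}, all
$\CP^2$-bundles and $\HP^2$-bundles have $\Theta>1/10$.

By Theorem \ref{thm:generators}, $M$ is bordant to a sphere or to a
disjoint union of such bundles. We use spin bordism if $M$ is spin, and
oriented bordism otherwise. Theorems \ref{thm:bordism} and
\ref{thm:surgery} give $\Theta(M)\ge1/10$. The last assertion follows from
\eqref{eq:additive}, since $4\pi e\log10<79$, together with Petean's
theorem \cite{P} in the excluded case.
\end{labeleddemo}

\section{Manifolds with Symmetric Faces}\label{sec:faces}

Put $\Lambda=SO(3)=Sp(1)/\{\pm1\}$, with the metric of curvature $1$. Fix
an integer $d$, which we enlarge finitely many times below. Call a
collapsing family \emph{admissible} if each chart has at most $d$ fibers,
all equal to $\Lambda$, $\HP^2$ or $\RP^4$, and $|H|\le d$. Let
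$J_*(X)\subseteq\Om_*(X)$ consist of the classes of closed manifolds with
admissible families. It is a $\bZ[\Bo]$-submodule containing all
$\HP^2$-bundles. By Proposition \ref{prop:collapse}, its elements have
representatives with $\Theta$ bounded below in terms of $d$ alone.

Let $R_*(X)$ be the corresponding relative bordism group. A cycle is a
compact spin manifold $U\to X$ with an admissible family on $\partial U$.
It represents zero if this family extends over some spin manifold
$U'\to X$ with $\partial U'=\partial U$ and with $U\cup-U'$ null-bordant.
Thus $\Om_*(X)/J_*(X)$ embeds in the $\bZ[\Bo]$-module $R_*(X)$.

\begin{defn}
A \emph{$j$-faced manifold} is a compact manifold with corners $U$, with
faces $\partial_1U,\dots,\partial_jU$, and with an action of $\Lambda$ on
each face that preserves its intersections with the others. For each set
$I$ of indices, the actions with $i\in I$ must commute on
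$\partial_IU=\bigcap_{i\in I}\partial_iU$ and define a free action of
$\Lambda^I$. Bordisms have one further face, with no action.
\end{defn}

This is a variant of the Baas-Sullivan manifolds used in \cite{F2,H2}. We
extend each action over an equivariant collar of its face, and round the
corners using the collar coordinates. All auxiliary data are taken to be
constant along collars.

The rounded boundary has a \emph{canonical} admissible family. Choose a
weight $\phi_i$ that is a function of the $i$-th collar coordinate and is
supported in that collar, with $\max\phi_i=1$ on the boundary. Choose a
metric which, near the support of $\phi_i$, is invariant under the $i$-th
action, and in which the standard fundamental vector fields of all actions
in use at a point are orthonormal. These conditions are convex, so an
invariant partition of unity provides such a metric. Now scale the $i$-th
orbits by $\eps^{\phi_i}$.

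Any two choices are joined by a path, which gives an admissible family on a
cylinder. The construction also applies to bordisms. So a spin $j$-faced
manifold $U$ over $X$ has a bordism invariant $\rho(U)\in R_*(X)$.

We now describe the singular fibration. Let $\Sigma$ be a spin
$(j-1)$-faced manifold. Let $Q\to\Sigma$ be a principal $Sp(1)$-bundle to
which the actions on the faces lift, and put $\nu=Q\times_{Sp(1)}\bH$.
Choose a metric on $\Sigma$ whose boundary metric is as above. Choose a
section $s$ of $\nu$, equivariant on the faces and transverse to zero.
Multiplying $s$ by an invariant automorphism of $\nu$ that equals
$(ds\,ds^*)^{-1/2}$ on the zero set, we may assume that $ds$ is a
Riemannian submersion there. Let $\chi\co[-1,1]\to[0,1]$ be $1$ near $0$
and vanish near $\pm1$. In the bundle of real projective spaces
$\bP(\nu\oplus\bR)$ over $\Sigma\times[-1,1]$, define
\begin{equation}\label{eq:Vdef}
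\cV=\bigl\{(x,t,[v:w]):\ \chi(t)\langle s(x),v\rangle+tw=0\bigr\}.
\end{equation}
The section $A=(\chi s,t)$ is transverse to zero, so $\cV$ is smooth. Its
fibers are copies of $\RP^3$, except over the zeros of $A$, where they are
copies of $\RP^4$.

Near $t=\pm1$ the equation is $w=0$, so there $\cV$ is the principal
$\Lambda$-bundle $\bP(\nu)=Q/\{\pm1\}$. We take these two ends as the
$j$-th face. The other faces lie over those of $\Sigma$. In this way $\cV$
is a $j$-faced manifold.

Let $\gamma$ be the tautological line bundle. The hypersurface has normal
bundle $\gamma$, so $T\cV$ is stably isomorphic to
$T\Sigma\oplus(\nu\otimes\gamma)$. The bundle $\nu\otimes\gamma$ is
associated to the principal $Sp(1)$-bundle
$Q'=Q\times_{\{\pm1\}}S(\gamma)$. Hence $\cV$ admits a spin structure.

\begin{lemma}\label{lem:vanish}
For $d$ large enough, $\rho(U)=0$ in each of the following cases, for any
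spin structure and any map to $X$.
\begin{enumerate}
\item $U=\cV$.
\item $U$ is an $\HP^2$-bundle over a $j$-faced manifold, pulled back from
the orbit spaces on the faces.
\item $U$ has one face, and the action on it extends to an action on $U$
with isotropy groups of order at most $d$.
\end{enumerate}
\end{lemma}

\begin{demo}
In cases (1) and (2), choose a connection on the $\RP^4$-bundle or
$\HP^2$-bundle that is pulled back from the orbit spaces near the faces. In
case (1) it should come from $Q$. Giving this fiber the weight
$\phi_0\equiv1$ defines an admissible family on all of $U$. In case (1) the
charts are hypersurface charts.

On the boundary we connect this family to a canonical one by varying the
weights along a cylinder. First raise the weights of the actions inherited
from the base from $0$ to $\phi_i$. Then lower $\phi_0$ linearly, to
$\phi_j$ in case (1) and to $0$ in case (2). The maximum of the weights
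remains $1$. The final family is canonical, because the hypersurface is
invariant under the inherited actions and equals $\bP(\nu)$ on the support
of $\phi_j$.

In case (3), choose an invariant metric on $U$ with orthonormal fundamental
vector fields, and scale the orbits by $\eps$. The slice theorem provides
quotient charts.
\end{demo}

Now let $P$ be a finite $\Lambda^r$-complex. Regard it as an
$Sp(1)^r$-space and put $\cG=P_{hSp(1)^r}$. A map $U\to\cG$ is given by
principal $Sp(1)$-bundles $Q_1,\dots,Q_r$ over $U$ and an equivariant map
from their fiber product to $P$.

A \emph{$j$-cycle} is a spin $j$-faced manifold with such data in which
$Q_1,\dots,Q_j$ are trivialized. The map is then determined by a map
$\varphi\co Q_{j+1}\times_U\dots\times_UQ_r\to P$. We require that the
actions on the faces lift, commuting with each other, to
$Q_{j+1},\dots,Q_r$, and that over $\partial_iU$ the map $\varphi$ is
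equivariant for the $i$-th factor of $\Lambda^r$. Thus a $0$-cycle is a
closed spin manifold over $\cG$. An $r$-cycle is an $r$-faced spin manifold
with a map to $P$ that is equivariant on the faces. Let $\cC_*(P)$ be the
bordism group of $r$-cycles.

\begin{prop}\label{prop:replace}
For every closed spin manifold $M\to\cG$ there is an $r$-cycle $U$ with
$\rho(U)=[M]$ in $R_*(\cG)$. If $r=1$, we can arrange that the map
$\partial U/\Lambda\to P_{h\Lambda}$ lifts to $\cG$.
\end{prop}

\begin{demo}
We show how to replace a $(j-1)$-cycle $U$ by a $j$-cycle with the same
$\rho$. Choose a section $\sigma$ of $\nu=Q_j\times_{Sp(1)}\bH$ that is
equivariant on the faces and transverse to zero. This is possible because
the actions are free. The zero set $\Sigma$ is a $(j-1)$-cycle. We may
assume that on a tubular neighborhood $D(\nu)$ of $\Sigma$, all data are
pulled back from $\Sigma$ and $\sigma$ is the tautological section.

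Form $\cV$ from $\Sigma$ and $Q=Q_j$. Give it the bundle $Q'$ in place of
$Q_j$, and pull back the other bundles from $\Sigma$. Since
$Q'/\{\pm1\}=Q/\{\pm1\}$ and $-1$ acts trivially on $P$, the map $\varphi$
on $\Sigma$ induces one on $\cV$.

The bundle $\nu\otimes\gamma=\operatorname{Hom}(\gamma,\nu)$ has the
section $\sigma'\co(v,w)\mapsto v$. By \eqref{eq:Vdef}, it vanishes exactly
on $\{(x,0,[0:1])\}\cong\Sigma$. Near this set $\cV$ is the graph
$t=-\langle s(x),v\rangle$, with $w=1$. So $\cV$ contains a second copy of
$D(\nu)$, carrying the same bundles, map and section as the copy in $U$.
The projection $\cV\to\Sigma$ restricts to a homotopy equivalence on this
copy. Hence the spin structure of $D(\nu)\subseteq U$ extends over $\cV$.

Remove the interiors of the two copies and glue:
\[
U'=\bigl(U\setminus\mathring D(\nu)\bigr)\cup
-\bigl(\cV\setminus\mathring D(\nu)\bigr).
\]
Gluing $U\times[0,1]$ and $-\cV\times[0,1]$ along $D(\nu)\times\{1\}$ gives
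a $j$-faced bordism over $\cG$ from $U\sqcup-\cV$ to $U'$. So
$\rho(U')=\rho(U)$ by Lemma \ref{lem:vanish}.

The sections $\sigma$ and $\sigma'$ combine to a nowhere vanishing section
on $U'$, which trivializes the $j$-th bundle. On the new face, which
consists of two copies of $Q_j/\{\pm1\}$ over $\Sigma$, the resulting map
is the one induced by $\varphi$. It is therefore equivariant, and $U'$ is a
$j$-cycle. If $r=1$, the orbit space of $\partial U'$ is two copies of
$\Sigma$, and $\Sigma$ maps to $\cG$.
\end{demo}

For the rest of this section, and in Section \ref{sec:nsc} up to the end of
the proof of Theorem \ref{thm:fg}, all groups are localized at $2$.
``Finitely generated'' then means over $\bZ_{(2)}[\Bo]$.

\begin{lemma}\label{lem:k}
The map $\rho\co\cC_*(P)\to R_*(\cG)$ factors through a quotient module
$k_*(P)$ with the following properties.
\begin{enumerate}
\item If $\Lambda^r$ acts freely on $P$, then $k_*(P)$ is finitely
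generated.
\item Let $r=1$ and $N=P_{h\Lambda}$, and let $\zeta\to N$ be the adjoint
bundle. Passing to $\partial U/\Lambda$ gives an exact sequence
\[
ko_n(P)\to k_n(P)\xrightarrow{\ \partial\ }
ko_{n-4}(N)\oplus ko_{n-1}(N^\zeta).
\]
\end{enumerate}
\end{lemma}

\begin{demo}
The vertical tangent bundle of a principal $\Lambda$-bundle is the pullback
of the adjoint bundle $\zeta$. It is also trivialized by the fundamental
vector fields. These two descriptions give two lifts of the action to the
tangent bundle. They differ by the adjoint representation, which is
nontrivial on $\pi_1(\Lambda)$, so on each component exactly one of them
lifts to a given spin structure. Thus a spin structure on $\partial_IU$
amounts, on each component, to a subset $I'\subseteq I$ and a spin
structure on $T(\partial_IU/\Lambda^I)\oplus\bigoplus_{i\in I'}\zeta_i$.

Define \emph{framed} $r$-cycles in the same way as spin ones, using a
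stable framing that is invariant under one of the two lifts on each
component of each face. Adding a map to a space $T$ that is invariant on
the faces gives a homology theory in $T$. The axioms follow from
transversality on the orbit spaces. Let $C$ be a spectrum representing this
theory.

Filter the cycles by the largest codimension of a corner. Passing to the
orbit spaces of the deepest corners gives long exact sequences, whose
relative terms are the framed bordism theories of the Thom spaces of
$\bigoplus_{i\in I'}\zeta_i$ over $P_{h\Lambda^I}$, for $I'\subseteq I$.
Spin cycles have the same filtration, with spin bordism in place of framed
bordism. Transversality defines a map from $M\mathrm{Spin}_*(C\wedge T_+)$
to the bordism group of spin $r$-cycles over $T$. It is an isomorphism on
the relative terms by the Pontryagin-Thom theorem, and hence an
isomorphism.

Put $k_*(P)=ko_*(C)$. By Theorem \ref{thm:generators}(2), this is the
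quotient of $\cC_*(P)$ by the $\HP^2$-bundles over $r$-cycles. These lie in
the kernel of $\rho$ by Lemma \ref{lem:vanish}. Now evaluate the exact
sequences on $ko$. This gives (2). It also gives (1), because the spaces
$P_{h\Lambda^I}\simeq P/\Lambda^I$ are then finite complexes up to
homotopy.
\end{demo}

\begin{cor}\label{cor:free}
If $\Lambda^r$ acts freely on $P$, then $\Om_*(\cG)/J_*(\cG)$ is finitely
generated for $d$ large enough.
\end{cor}

\begin{demo}
By Proposition \ref{prop:replace} it is a submodule of $\rho(k_*(P))$.
\end{demo}

\section{Applications to Non-Simply Connected Manifolds}\label{sec:nsc}

The topological content of Theorem \ref{thm:B} is the following finiteness
statement.

\begin{thm}\label{thm:fg}
Let $G$ be a finite group and $Z$ a finite $G$-complex. For $d$ large
enough, $\Om_*(Z_{hG})/J_*(Z_{hG})$ is finitely generated at the prime $2$.
\end{thm}

Recall from Theorem \ref{thm:generators}(2) that $\Om_*(X)/J_*(X)$ is a
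quotient of $ko_*(X)$. We will decompose $ko_*(Z_{hG})$ into pieces covered
by Corollary \ref{cor:free} and pieces with cyclic isotropy. We treat the
latter first.

\begin{prop}\label{prop:cyclic}
Let $G$ be a finite $2$-group and $Z$ a compact $G$-manifold with cyclic
isotropy groups. Suppose that a central involution $z$ acts trivially on
$Z$, and acts by $-1$ on a quaternionic $G$-line bundle $\nu$ over $Z$.
Then Theorem \ref{thm:fg} holds for $Z$.
\end{prop}

\begin{demo}
The only involution in an isotropy group is $z$, so $G$ acts freely on
$S(\nu)$. Put $\bar G=G/\langle z\rangle$ and $P=S(\nu)/G$. Then $P$ is a
compact $\Lambda$-manifold, with $\cG\simeq Z_{hG}$ and
$N\simeq Z_{h\bar G}$. The bundle $\zeta$ comes from the adjoint bundle of
$\nu$, which is a $\bar G$-bundle over $Z$.

For $\tau=0$ or $\zeta$, put $L^\tau=ko_*(N^\tau)$. Let
$D^\tau\subseteq L^\tau$ be spanned by the classes $\partial\cW/\bar G$,
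where $\cW$ is a compact $\bar G$-manifold over $Z$, free on its boundary,
with an equivariant spin structure on $T\cW\oplus\tau$. Call a module
\emph{almost finitely generated} if $2^b$ times it is finitely generated
for some $b$. This class is closed under submodules, quotients and
extensions.

\smallskip
\emph{Step 1: $L^\tau/D^\tau$ is almost finitely generated.} Consider the
map
\[
\bigvee_{A\subseteq\bar G}\bar G_+\wedge_A(Z^A)^\tau\to Z^\tau .
\]
It is onto on the rational homology of every fixed set. The rational
$\bar G$-equivariant stable category is semisimple, and is described by
these homology groups \cite[Appendix A]{GM}. So a nonzero multiple of the
identity of the finite spectrum $Z^\tau$ factors through this map. It is
therefore enough to prove the claim with $(\bar G,Z)$ replaced by
$(A,Z_0)$, where $Z_0$ is a component of $Z^A$. The case $A=1$ is clear.

Suppose that $A$ has order $a>1$. Its preimage in $G$ is cyclic of order
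$2a\ge4$, and splits $\nu|_{Z_0}$ into two eigenlines. Consequently
$\zeta=\bR\oplus(\ell^2\otimes\chi)$ on $Z_0$, where $\ell$ is a complex
line bundle with trivial action and $\chi$ is a faithful character of $A$.
The bundle $\zeta\oplus\chi$ is equivariantly spin, so we may replace the
twist $\zeta$ by $\chi$. Write $L_0=ko_*(Z_0\times BA)$ and
$L_1=ko_*((Z_0\times BA)^\chi)$, and let $D_0,D_1$ be the submodules
spanned by boundaries as above.

The space $BA$ is the circle bundle of $\lambda^a$, where $\lambda$ is the
universal line bundle over $BS^1$, and $\lambda$ pulls back to $\chi$. This
gives an exact sequence
\[
ko_{*+1}\bigl((Z_0\times BS^1)^{\lambda+\lambda^a}\bigr)
\xrightarrow{\ \delta\ }L_1\to ko_*\bigl((Z_0\times BS^1)^\lambda\bigr).
\]
Modulo the image of the finitely generated module $ko_*(Z_0)$, the middle
term is a torsion group. Modulo the same image, the torsion in the last
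term has bounded exponent. To see this, use that $ko\to ku\to ko$ is
multiplication by $2$, and that the relative $ku$-homology is a direct sum
of shifted copies of $ku_*(Z_0)$. So $L_1/\operatorname{im}\delta$ is
almost finitely generated.

The image of $\delta$ is spanned by circle bundles
$S(\lambda^a)=S(\lambda)/A$ over closed manifolds $F$ for which
$TF\oplus\lambda$ is spin. Let $\cW=D(\lambda)$, with $A$ acting on the
fibers by $\chi^{\pm1}$. Then $T\cW\oplus\chi$ is equivariantly spin. The
Euler class of $\lambda\otimes\chi^{\pm1}$ is nonzero modulo $2$ on each
component of $F\times BA$. By the Gysin sequence,
$H^1(\cW_{hA};\bZ/2)\to H^1(S(\lambda^a);\bZ/2)$ is onto. So every twisted
spin structure on the boundary extends over $\cW$. Thus
$\operatorname{im}\delta\subseteq D_1$, and $L_1/D_1$ is almost finitely
generated.

The zero section of $\chi$ induces a map $L_0\to L_1$. Its kernel comes
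from the finite complex $Z_0\times S(\chi)/A$. If $\cW$ defines an element
of $D_1$, then $\cW\times D(\chi)$ is equivariantly spin with free
boundary. It defines an element of $D_0$ that maps to the given one. Hence
$L_0/D_0$ is almost finitely generated as well.

\smallskip
\emph{Step 2: for every $b$, the image of $ko_*(\cG^\tau)$ in
$L^\tau/2^bL^\tau$ is finitely generated.} The target embeds in
$(ko/2^b)_*(N^\tau)$. Choose $F$ as in Proposition \ref{prop:MNN} for
$h=ko/2^b$. The isotropy groups of $Z\times F$ are both cyclic and
elementary abelian, so they lie in $\langle z\rangle$. Therefore $\bar G$
acts freely on $(Z\times F)/\langle z\rangle$. So the map
$(Z\times F)_{hG}\to N$ factors up to homotopy through the finite complex
$(Z\times F)/G$, and the claim follows.

\smallskip
\emph{Step 3: conclusion.} Put $L=L^0\oplus L^\zeta$ and
$D=D^0\oplus D^\zeta$, graded as in Lemma \ref{lem:k}(2). Let
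$L'\subseteq L$ be the image of $ko_*(\cG)\oplus ko_*(\cG^\zeta)$. By Steps
1 and 2, $(L'+D)/D$ is finitely generated.

Given $\cW$ as in the definition of $D^\tau$, let $U$ be the quotient by
$\bar G$ of the frame bundle of $\zeta$ over $\cW$. This is a manifold,
since $\bar G$ acts freely on $S(\nu)/\{\pm1\}$. It is spin, since $\zeta$
is trivial on its frame bundle. It is a $1$-cycle, and
$\partial[U]=\pm[\partial\cW/\bar G]$. By Lemma \ref{lem:vanish}(3),
$\rho(U)=0$. Thus $D\subseteq\partial(\ker\rho)$.

The kernel of $\partial$ is a quotient of $ko_*(P)$, so it is finitely
generated. It follows that $\rho(\partial^{-1}L')$ is finitely generated.
By Proposition \ref{prop:replace}, this module contains
$\Om_*(\cG)/J_*(\cG)$.
\end{demo}

The next lemma splits off the isotropy of higher rank.

\begin{lemma}\label{lem:split}
Let $K=Sp(1)^m$, and let $X$ be a finite $K$-complex with finite isotropy
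groups. Let $E$ be a central subgroup of rank at least $2$ such that every
isotropy group containing $E$ equals $E$. Then there is a representation
$W$ of $K$ with $W^E=0$ such that $ko_*(X_{hK})$ is spanned by the images
of $ko_*(X^E_{hK})$ and $ko_*((X\times S(W))_{hK})$.
\end{lemma}

\begin{demo}
Let $H\subseteq K$ be a finite subgroup not containing $E$. There is a
character of $HE$ that is trivial on $H$ and nontrivial on $E$. Any
irreducible constituent of the representation of $K$ induced from it has a
nonzero $H$-fixed vector and no nonzero $E$-fixed vector. Taking a finite
sum, we obtain a real representation $W_0$ with $W_0^E=0$, and with
$W_0^H\ne0$ whenever $H$ is an isotropy group other than $E$ or a cyclic
subgroup of $E$. We may assume that its dimension is divisible by $8$. It
is spin, because $K$ is simply connected.

Let $e\in ko^*(BK)$ be the Euler class of $W_0$, and put
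$L=ko_*(X_{hK})$. The class $e$ vanishes on every orbit outside $X^E$. By
induction on cells, it acts nilpotently on $ko_*(X_{hK},X^E_{hK})$. So for
large $j$, the submodule $e^jL$ lies in the image $L'$ of
$ko_*(X^E_{hK})$.

We claim that the descending chain $e^jL$ stabilizes. The Euler class of
$W_0$ in $RO(E)$ is zero, since it vanishes on all cyclic subgroups. As
$ko^i(BE)=KO^i(BE)$ for $i\le0$, some multiple $\Bo^ce$ vanishes on $BE$.
So $\Bo^ce$ vanishes on every orbit of $X$, and is nilpotent in
$ko^*(X_{hK})$. A power of $e$ therefore lifts to $h^*(X_{hK})$, where $h$
is the fiber of a power of $\Bo$ acting on $ko$.

The $ko$-module $h$ has finitely many nonzero homotopy groups, all finitely
generated. The rational cohomology of $X_{hK}$ vanishes in large degrees.
So after multiplying by a further power of $e$, the lift has finite order.
It then lifts to $h'^{\,*}(X_{hK})$, where $h'$ is the fiber of
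multiplication by this order on $h$. The $ko$-module $h'$ is built from
finitely many copies of $H\bZ/2$.

Now $H_*(X_{hK};\bZ/2)$ is dual to a finitely generated module over
$H^*(BK;\bZ/2)$, which is a quotient of $ko^*(BK)$. Hence $h'_*(X_{hK})$
is an Artinian graded $ko^*(BK)$-module. Multiplication by a power of $e$
on $L$ factors through this module, and the claim follows.

Choose $i$ such that $e^iL=e^{i+j}L$ for all $j$. Then
$e^iL\subseteq e^iL'$, so $L=L'+\ker e^i$. By the Gysin sequence,
$\ker e^i$ is the image of $ko_*((X\times S(W))_{hK})$ with $W=iW_0$.
\end{demo}

\begin{labeleddemo}{Proof of Theorem \ref{thm:fg}}
By transfer to a Sylow subgroup, we may assume that $G$ is a $2$-group. By
Proposition \ref{prop:MNN}, we may assume that the isotropy groups of $Z$
are cyclic or elementary abelian. Up to equivariant homotopy, $Z$ is a
compact $G$-manifold with boundary.

Embed $G$ in $Sp(m)$, put $K=Sp(1)^m$, and replace $Z$ by
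$Z\times Sp(m)/K$. The projection is onto in $ko$-homology of the Borel
constructions, by the quaternionic projective bundle theorem. Now $Z$
carries quaternionic $G$-line bundles $\nu_1,\dots,\nu_m$, and each
isotropy group acts faithfully on their sum. Let $X$ be the quotient by $G$
of the principal $K$-bundle $S(\nu_1)\times_Z\dots\times_ZS(\nu_m)$. It is
a compact $K$-manifold with $X_{hK}\simeq Z_{hG}$, and its isotropy groups
are isomorphic to those of $Z$.

Every involution of $K$ is central. We argue by induction on the number of
central subgroups of rank at least $2$ that have fixed points in $X$. Let
$E$ be a maximal one, of rank $r$. An isotropy group containing $E$ is
elementary abelian, and so equals $E$. Apply Lemma \ref{lem:split}. The
space $X\times S(W)$ arises in the same way from a sphere bundle over $Z$,
and has no $E$-fixed points. It is covered by the inductive hypothesis.

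To treat $X^E$, write $K=Sp(1)^r\times K'$, choosing the $r$ factors so
that $E$ projects isomorphically onto $\{\pm1\}^r$. Then $K'$ acts freely
on $X^E$, and $\Lambda^r$ acts freely on $P=X^E/K'$. Since
$X^E_{hK}\simeq P_{hSp(1)^r}$, Corollary \ref{cor:free} applies.

It remains to consider the case in which all isotropy groups of $Z$ are
cyclic. The non-free locus is then the disjoint union of the fixed sets
$Z^z$ of the involutions $z\in G$. The $ko$-homology of $Z_{hG}$ relative
to this locus is that of a finite pair, and so is finitely generated. The
Borel construction of the locus is the disjoint union, over conjugacy
classes, of the spaces $Z^z_{hC(z)}$, where $C(z)$ is the centralizer. On
each $C(z)$-orbit of components of $Z^z$, the element $z$ acts by $-1$ on
some $\nu_i$. Proposition \ref{prop:cyclic} completes the proof.
\end{labeleddemo}

We now return to integral coefficients. Call a graded $\bZ[\Bo]$-submodule
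of $\Om_*(X)$ \emph{uniform} if, for some $\theta>0$, each of its nonzero
homogeneous elements has a representative of positive scalar curvature with
$\Theta\ge\theta$. A finite sum of uniform submodules is uniform, by taking
disjoint unions. Each $J_*(X)$ is uniform.

\begin{prop}\label{prop:uniform}
For $\pi$ as in Theorem \ref{thm:B}, there is a uniform submodule
$J\subseteq\Om_*(B\pi)$ such that $\Om_*(B\pi)/J$ is finitely generated
over $\bZ[\Bo]$.
\end{prop}

\begin{demo}
Each $\Om_n(B\pi)$ is a finitely generated abelian group. So it is enough
to arrange finite generation after localizing at each of finitely many
primes, including $2$, and after inverting those primes.

In both cases $B\pi\simeq Z_{hG}$ with $G$ finite and $Z$ a finite
$G$-complex. In case (1), $Z$ is a point. In case (2), $Z$ is the quotient
of the contractible complex by a torsion-free normal subgroup of finite
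index. Theorem \ref{thm:fg} therefore handles the prime $2$.

After inverting $2$ and the orders of the isotropy groups, $B\pi$ has the
homology of the finite complex $Z/G$. The ring $\Om_*[\frac12]$ is
polynomial, hence coherent. By induction on cells, the localized bordism of
$Z/G$ is finitely generated over the localized bordism ring. By Theorem
\ref{thm:generators}(1), it is finitely generated over the localization of
$\bZ[\Bo]$ modulo $\HP^2$-bundles. This finishes case (2).

In case (1), let $S$ be a Sylow subgroup at an odd prime $p$. The map
$\Om_*(BS)\to\Om_*(B\pi)$ is onto at $p$. The reduced bordism of $BS$ is
generated as an $\Om_*$-module by products of lens spaces, with at most
$\operatorname{rank}S$ factors. This is due to Conner and Floyd \cite{CF}
for cyclic $S$, and to Hanke \cite{H1} for elementary abelian $S$. A lens
space of dimension at least $3$ occurring here has $\Theta\ge1/|S|$. By
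\eqref{eq:bundle}, the products containing such a factor generate an
$\Om_*$-submodule that is uniform. The other generators are finitely many
tori, and we again use Theorem \ref{thm:generators}(1).
\end{demo}

\begin{labeleddemo}{Proof of Theorem \ref{thm:B}}
Take $J$ as in Proposition \ref{prop:uniform}. Since $\bZ[\Bo]$ is
Noetherian, the submodule $\Om_*^+(B\pi)/J$ is generated by finitely many
connected manifolds $M_1,\dots,M_k$ of positive scalar curvature. We may
assume that they have dimension at least $3$, because $2$-spheres bound
over $B\pi$. By \eqref{eq:bundle},
$\Theta(M_i\times\Bo^l)\ge0.14\,\Theta(M_i)$ for all $l$. So all of
$\Om_*^+(B\pi)$ is uniform, say with constant $\theta$.

If $Y(M)>0$, the class of $M$ lies in $\Om_n^+(B\pi)$. Theorems
\ref{thm:bordism} and \ref{thm:surgery} give
$\Theta(M)\ge\min\{\theta,\frac1{10}\}$. The additive estimate follows from
\eqref{eq:additive}.
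\end{labeleddemo}

\begin{labeleddemo}{Proof of Corollary \ref{cor:C}}
The module $\Om_*(B\pi)/\Om_*^+(B\pi)$ is finitely generated over
$\bZ[\Bo]$. Its submodule of elements killed by a power of $\Bo$ is
therefore concentrated in finitely many degrees. If $n$ is large and
$\alpha(M)=0$, Theorem \ref{thm:stable} shows that the class of $M$ lies in
$\Om_n^+(B\pi)$. Then $Y(M)>0$, and Theorem \ref{thm:B} applies.

For large $n$, finite generation also shows that $M$ is bordant over $B\pi$
to the disjoint union of a manifold of positive scalar curvature and a
product $M'\times\Bo$. We have $Y(\Bo)\ge0$ by \cite{P}. So $Y(M)\ge0$ by
the product and bordism theorems of \cite[Sections 2 and 3]{BR}. If
$\alpha(M)\ne0$, then $Y(M)$ is not positive, and so it is zero.
\end{labeleddemo}

\begin{prob}
Does Theorem \ref{thm:B} hold for every finite group, and without the spin
hypothesis? At odd primes, what is missing is a substitute for the
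fibration \eqref{eq:Vdef}.
\end{prob}

\begin{prob}
Let $\theta_n$ be the infimum of $\Theta(M)$ over simply connected
$n$-manifolds with $Y(M)>0$. Theorem \ref{thm:A} gives $\theta_n\ge1/10$
for $n\ge5$. Does $\theta_n$ converge, and to what?
\end{prob}

\end{document}
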